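# Non-homeomorphic subspaces of $\ell_p$ for $0<p<1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $0<p<1$ we construct continuum many pairwise non-homeomorphic closed subspaces of $\ell_p$, none of which is an absolute retract. Thus Kadec's theorem fails for quasi-Banach spaces, and Klee's density problem has a negative answer for them. We also characterize the compact metric spaces on which every continuous vector-valued function can be approximated by functions of finite-dimensional range.

## 1. Introduction

Kadec [11] proved that all separable infinite-dimensional Banach spaces are homeomorphic. The familiar non-locally convex spaces have the same topological type; for $\ell_p$ and $L_p$ this is seen from the Mazur map. More generally, a separable infinite-dimensional complete metric linear space is homeomorphic to $\ell_2$ if it is an absolute retract (Dobrowolski and Toruńczyk [4]), and it is an absolute retract if it has a basis (Dobrowolski [3]).

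We show that Kadec's theorem fails for quasi-Banach spaces, and that the number of topological types is as large as cardinality permits. For each $0<p<1$ we construct closed subspaces $Z_t$ of $\ell_p$, indexed by the Cantor set, such that a given separable metric space has a retract homeomorphic to $Z_t$ for at most countably many $t$. In particular, continuum many of these spaces are pairwise non-homeomorphic. None of them is an absolute retract.

The reason is a failure of approximation. The factorization theorems of Kalton and Tam [15] concern strongly approximable operators, that is, members of the smallest linear space of operators which contains those of finite rank and is closed under pointwise limits of bounded nets. In a Banach space, even when such linear approximation is impossible, partitions of unity give a nonlinear substitute. Call a continuous map into a topological vector space *finite-dimensional* if its range lies in a finite-dimensional linear subspace. Call a metric linear space $X$ *admissible* if every continuous map from a compact metric space into $X$ is a uniform limit of finite-dimensional maps. Klee [16] asked whether every $X$ is admissible.

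Cauty [2] answered this negatively for general metric linear spaces (see also [13]), using Dranishnikov's infinite-dimensional compactum of finite cohomological dimension [5]. His construction does not provide a quasi-norm. The question appears as Problem 7.1 of Kalton [12], and the quasi-Banach case is recorded as open in [1]. Our spaces $Z_t$ are not admissible, although as subspaces of $\ell_p$ they have cotype 2 and separating duals. We know of no earlier construction of infinitely many topological types, even among separable infinite-dimensional complete metric linear spaces.

The idea of generating a linear space from a compactum of Dranishnikov's kind is Cauty's. We build our compacta by a version of the Edwards–Walsh modification [21], controlled by Miller's theorem [19] as in Dydak–Walsh [7] and Levin [18]; Lemmas 7 and 8 are adaptations of that work. The final use of separability is modelled on Johnson and Szankowski [10]. The new ingredients are Lemmas 2–6, which turn an $\ell_p$-estimate into a homotopy obstruction depending on finitely many scales, and the branching construction in Theorem 9.

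In Section 3 we apply the main theorem to retractions and to continuous sections of quotient maps. We also give examples which are $p$-normable for all $p<1$ at once. In Section 4 we determine the compact metric spaces for which Klee's question has a positive answer, and show that the subspaces of any one $\ell_p$, $p<1$, already decide it.

Background on quasi-Banach spaces can be found in [14], and on homotopy theory in [9]. Scalars are real and maps are continuous. In a metric space, $B(A,r)$ denotes the set of points at distance at most $r$ from the set or point $A$. A set is *$(N,r)$-small* if it is a union of at most $N$ sets of diameter at most $r$. The *support* of a function is the set where it is nonzero. Polyhedra are compact, and a map is *essential* if it is not homotopic to a constant.

## 2. The main theorem

Fix $0<p<1$. For $k\ge0$ define
$$c_k=(5\cdot2^k)^{1/p},\qquad \eta_0=\tfrac12,\qquad \eta_{k+1}^{1-p}c_{k+1}^p=\tfrac12\eta_k,$$
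$$\theta_k=\frac{\eta_k}{4c_{k+2}},\qquad N_k=\Big\lceil\frac{2c_{k+1}}{\eta_k}\Big\rceil,\qquad n_k=3N_k^3.$$
The $\eta_k$ decrease, the $N_k$ increase strictly, and $N_k>k$. It is important that these numbers depend only on $p$.

Let $M$ be a compact metric space. The first lemma uses the device of cutting out balls of varying radius, familiar from random metric partitions (cf. [17]).

**Lemma 1.** *For every $r>0$ there is a finite list $\Pi(r)$ of finite partitions of unity on $M$, consisting of nonzero functions with supports of diameter at most $r$, with the following properties for each $x\in M$. At least half of the partitions contain a function equal to $1$ at $x$. The number of functions in a partition which do not vanish at $x$ is on average at most $2$.*

*Proof.* Let $x_1,\dots,x_m$ be an $r/4$-net, let $n=2m^2$, and choose $r/4=\rho_0<\dots<\rho_n=r/2$. For $1\le l\le n$ take $h_{i,l}:M\to[0,1]$ equal to $1$ where $d(x,x_i)\le\rho_{l-1}$ and to $0$ where $d(x,x_i)\ge\rho_l$. The $l$-th partition consists of the nonzero functions among
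$$h_{i,l}\prod_{i'<i}(1-h_{i',l}),\qquad 1\le i\le m.$$
Given $x$, for all but at most $m$ values of $l$ every $h_{i,l}(x)$ is $0$ or $1$. For such $l$ exactly one function of the partition is nonzero at $x$. Both assertions follow, since $m\le n/2$ and $1+m^2/n\le2$. ∎

Fix these lists, and fix a point $x_\phi$ in the support of each function $\phi$ occurring in them. Given a finite or infinite sequence $s=(s_0,s_1,\dots)$ of positive numbers, write $\Pi_k=\Pi(s_k)$. Let $\mathcal F_k$ be the set of functions occurring in $\Pi_k$, let $F_k=\{x_\phi:\phi\in\mathcal F_k\}$, and let $\mathcal E_k$ be the linear span of $\mathcal F_0\cup\dots\cup\mathcal F_k$. We call $s$ a *scale* if, whenever $s_{k+1}$ is defined, $s_{k+1}\le s_k/2$ and
$$|h(x)-h(y)|\le\theta_k\|h\|_\infty\qquad(h\in\mathcal E_k,\ d(x,y)\le s_{k+1}).\tag{1}$$
Since $\mathcal E_k$ is finite-dimensional, a finite scale can be prolonged by any sufficiently small number.

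For an infinite scale define $j:M\to\ell_p$ by
$$j(x)=\Big(\big(2^k|\Pi_k|\big)^{-1/p}\phi(x)\Big)_{k\ge0,\ \alpha\in\Pi_k,\ \phi\in\alpha}.$$
By Lemma 1 the $k$-th block contributes at most $2^{1-k}$ to $\|j(x)\|^p$. So $j$ is continuous and $\|j(x)\|^p\le4$. For a nonempty compact $K\subset M$ let $Z(K,s)$ be the closed linear span of $j(K)$.

If $z=\sum\xi_ij(x_i)$ is a finite sum with $x_i\in K$, and $h\in\mathcal E_k$, put $z(h)=\sum\xi_ih(x_i)$. For fixed $h$ this is a finite linear combination of coordinates of $z$. It is therefore well defined and extends continuously to $Z(K,s)$. We say that $\phi\in\mathcal F_k$ is *$k$-heavy* for $z$ if $|z(\phi)|>\eta_k$. The support of such a function must meet $K$.

**Lemma 2.** *Suppose $z\in Z(K,s)$, $x\in K$ and $\|z-j(x)\|^p<1/4$. Then:*

*(a) some $0$-heavy function equals $1$ at $x$;*

*(b) the support of each $k$-heavy function meets the support of a $(k+1)$-heavy function;*

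*(c) a family of $k$-heavy functions with disjoint supports has at most $N_k$ members.*

*Proof.* If (a) failed, the block $k=0$ and Lemma 1 would give $\|z-j(x)\|^p\ge\frac12\,2^{-p}>\frac14$.

For the rest we use only that $\|z\|^p<5$. For each $k$ there is then $\alpha_k\in\Pi_k$ with
$$\sum_{\psi\in\alpha_k}|z(\psi)|^p\le c_k^p,\tag{2}$$
and hence also $\sum_{\psi\in\alpha_k}|z(\psi)|\le c_k$. Let $\beta_k=\sup\{|z(h)|:h\in\mathcal E_k,\ \|h\|_\infty\le1\}$. For such an $h$, the function $h-\sum_{\psi\in\alpha_{k+1}}h(x_\psi)\psi$ belongs to $\mathcal E_{k+1}$ and has norm at most $\theta_k$, by (1). Thus
$$|z(h)|\le\sum_{\psi\in\alpha_{k+1}}|h(x_\psi)|\,|z(\psi)|+\theta_k\beta_{k+1}.\tag{3}$$
In particular $\beta_k\le c_{k+1}+\theta_k\beta_{k+1}$. We claim that
$$\beta_k\le2c_{k+1}\qquad(k\ge0).\tag{4}$$
If $z=\sum\xi_ij(x_i)$ is a finite sum, then $\beta_k\le\sum|\xi_i|$, so (4) holds for large $k$. It follows for all $k$ by downward induction, because $2\theta_kc_{k+2}=\eta_k/2\le c_{k+1}$. By continuity (4) holds for all $z$ with $\|z\|^p<5$.

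Applying (4) to a signed sum of disjointly supported $k$-heavy functions gives (c). If (b) failed for a $k$-heavy $\phi$, then $|z(\psi)|\le\eta_{k+1}$ for all $\psi\in\alpha_{k+1}$ with $\phi(x_\psi)\ne0$. Then (2), (3) and (4) would give
$$|z(\phi)|\le\eta_{k+1}^{1-p}c_{k+1}^p+2\theta_kc_{k+2}=\eta_k,$$
a contradiction. ∎

Let $P$ be a compact metric space. A *carrier* $S$ from $P$ to a set $A\subset M$ assigns to each $x\in P$ a nonempty subset $S(x)$ of a fixed finite set $F\subset A$, so that $\{x:a\in S(x)\}$ is open for each $a\in F$. By *weights* for $S$ we mean a partition of unity $(\lambda_a)_{a\in F}$ on $P$ such that the closure of the support of $\lambda_a$ lies in this open set.

A compact set $P\subset M$ is *represented* in $Z(K,s)$ if there is a map $g:P\to Z(K,s)$ such that for each $x\in P$ some $x'\in K$ satisfies
$$d(x,x')<s_0,\qquad\|g(x)-j(x')\|^p<\tfrac14.\tag{5}$$

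**Lemma 3.** *(a) If $P$ is represented in $Z(K,s)$ and $m\ge1$, there is a carrier $S$ from $P$ to $F_m\cap B(K,s_m)$ such that $S(x)\subset B(x,3s_0)$ and $S(x)$ is $(N_k,8s_k)$-small for all $x$ and $1\le k\le m$.*

*(b) If $j:K\to Z(K,s)$ is a uniform limit of finite-dimensional maps, there is a carrier $S$ from $K$ to $K$ such that $S(x)\subset B(x,3s_0)$ and $S(x)$ is $(N_k,8s_k)$-small for all $x$ and all $k\ge1$.*

*Proof.* (a) A *chain* for $x$ is a sequence $\phi_0,\dots,\phi_m$ in which $\phi_k$ is $k$-heavy for $g(x)$ and consecutive supports meet. Its *end* is $a=x_{\phi_m}$. The end lies in $F_m\cap B(K,s_m)$, and the support of $\phi_k$ lies in $B(a,2s_k)$. Let $S(x)$ be the set of ends $a$ of chains for $x$ with $d(x,a)<3s_0$.

Each condition $a\in S(x)$ is open in $x$, and $S(x)$ is nonempty by (5) and Lemma 2(a),(b). If points of $S(x)$ have mutual distances greater than $4s_k$, the $k$-th terms of their chains have disjoint supports. By Lemma 2(c) there are at most $N_k$ such points. So $N_k$ balls of radius $4s_k$ cover $S(x)$.

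(b) Write a good finite-dimensional approximation as a finite sum $\sum h_i(x)z_i$ with $h_i$ continuous, and perturb the $z_i$ into the span of $j(K)$. We obtain a finite set $F\subset K$ and a map $g$ from $K$ into the span of $j(F)$ with $\|g(x)-j(x)\|^p<1/4$. The support of any function which is heavy for some $g(x)$ meets $F$. Take $m\ge 1$ with $N_m\ge|F|$ and repeat (a), now choosing the end of a chain in $F\cap\operatorname{supp}\phi_m$. Then $S(x)\subset F$, so the conditions with $k>m$ hold trivially. ∎

For the rest of this section $M$ is the Hilbert cube $Q=\{x\in\ell_2:|x_i|\le2^{-i}\}$. Its balls are convex. We call a set $V\subset Q$ *$(n,\epsilon)$-flat* if every polyhedron $R\subset V$ of dimension at most $n$ has a carrier $\Lambda$ to $Q$ with $|\Lambda(y)|\le3$ and $\Lambda(y)\subset B(y,\epsilon)$ for all $y\in R$. This property passes to subsets.

The point of the next lemma is that the bound $3N^3$ does not involve $n$.

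**Lemma 4.** *Let $V$ be $(n,\epsilon)$-flat, and let $T$ be a carrier from a compact metric space $P$ to $Q$. Suppose each $T(x)$ has at most $n$ points, is $(N,\rho)$-small, and satisfies $B(T(x),3N^2\rho)\subset V$. Then there is a carrier $T'$ from $P$ to $Q$ with*
$$|T'(x)|\le3N^3,\qquad T'(x)\subset B(T(x),\epsilon+3N^2\rho).$$

*Proof.* Let $F=\bigcup_xT(x)$ and take weights $(\lambda_a)$ for $T$. Let $J(x)\subset T(x)$ be the set of $a$ such that $x$ is in the closure of the support of $\lambda_a$. Then $J(x')\subset J(x)$ for all $x'$ near $x$.

For $1\le i\le N^2$ let $G_i$ be the set of $x$ for which at most $N$ of the sets
$$J(x)\cap B(a,3i\rho),\qquad a\in J(x),$$
are distinct. This condition persists when $J(x)$ is replaced by a subset, so $G_i$ is open.

The $G_i$ cover $P$. Indeed, split $J(x)$ into at most $N$ pieces of diameter at most $\rho$. The distances between points of two given pieces lie in an interval of length $2\rho$, which contains at most one of the numbers $3i\rho$. There are fewer than $N^2$ pairs of distinct pieces, so some $3i\rho$ avoids all these intervals. For this $i$ the set $J(x)\cap B(a,3i\rho)$ depends only on the piece containing $a$.

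Let $R$ be the union of the convex hulls of those subsets of $F$ which have at most $n$ points and lie in a ball $B(a,3N^2\rho)$ with $a\in F$. This is a polyhedron in $V$ of dimension less than $n$. Let $\Lambda$ be a carrier on $R$ given by flatness. On the open set where $\lambda_a>0$ define a map into $R$ by
$$w_{i,a}(x)=\frac{\sum_b\lambda_b(x)\,b}{\sum_b\lambda_b(x)},$$
where both sums run over $b\in F\cap B(a,3i\rho)$. Put
$$T'(x)=\bigcup\{\Lambda(w_{i,a}(x)):x\in G_i,\ \lambda_a(x)>0\}.$$
This is a carrier, and the required inclusion holds because $d(w_{i,a}(x),a)\le3N^2\rho$. For fixed $x$, the point $w_{i,a}(x)$ depends only on $J(x)\cap B(a,3i\rho)$. Hence each $i$ contributes at most $3N$ points to $T'(x)$. ∎

Now fix a polyhedron $L\subset Q$ with the homotopy type of $S^{n_1+1}$ with an $(n_1+2)$-cell attached by a map of degree $2$. It is $n_1$-connected and not contractible. Its homotopy groups are finite, by Serre's theorem that this holds for any simply connected finite complex with finite reduced homology. Fix $s_0>0$ for which there is a retraction
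$$f:B(L,15s_0)\to L.$$
In the rest of this section all scales begin with this $s_0$. A nonempty compact set $K\subset B(L,s_0)$ is *adapted* to a scale $s$ if, for every $k\ge1$ for which $s_k$ is defined,
$$32N_k^2s_k\le\tfrac12s_{k-1}\quad\text{and}\quad B(K,32N_k^2s_k)\text{ is }(n_{k+1},\tfrac12s_{k-1})\text{-flat}.\tag{6}$$

**Lemma 5.** *Let $K$ be adapted to an infinite scale $s$, and let $m\ge1$. Let $P$ be a compact metric space, $u:P\to Q$ a map, and $S$ a carrier from $P$ to $B(K,s_m)$. Suppose each $S(x)$ has at most $n_{m+1}$ points, lies in $B(u(x),6s_0)$, and is $(N_k,8s_k)$-small for $1\le k\le m$. Then $fu:P\to L$ is null-homotopic.*

*Proof.* For $k=m+1,m,\dots,1$ we construct carriers $T_k$ with
$$|T_k(x)|\le n_k,\qquad T_k(x)\subset B(S(x),s_{k-1}).$$
Start with $T_{m+1}=S$. Given $T_{k+1}$, each $T_{k+1}(x)$ is $(N_k,10s_k)$-small and lies in $B(K,2s_k)$. By (6), Lemma 4 applies with $\rho=10s_k$ and $V=B(K,32N_k^2s_k)$. It gives $T_k$, because $s_k+30N_k^2s_k+\frac12s_{k-1}\le s_{k-1}$.

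We have $u(x)\in B(L,8s_0)$, and so $T_1(x)\subset B(u(x),7s_0)\subset B(L,15s_0)$. Take weights for $T_1$ and put $v(x)=\sum\lambda_a(x)a$. The linear homotopy shows that $fu\simeq fv$. The values of $v$ lie in the union of the convex hulls of the sets $T_1(x)$. This is a polyhedron in $B(L,15s_0)$ of dimension less than $n_1$, and $f$ is null-homotopic on it since $L$ is $n_1$-connected. ∎

A *target* will mean a simply connected finite CW complex $C$ which contains $L$ as a subcomplex and has finite homotopy groups. A compact set $P\subset B(L,15s_0)$ is *$C$-essential* if $f:P\to C$ is essential.

**Lemma 6.** *For every finite scale $(s_0,\dots,s_m)$ with $m\ge1$ there is a target $C$, obtained from $L$ by attaching cells of dimension at least $m+2$, with the following property. If $K$ is adapted to an infinite scale $s$ beginning with $s_0,\dots,s_m$, then no compact set represented in $Z(K,s)$ is $C$-essential.*

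*Proof.* An abstract simplicial complex $W$ with vertices in $F_m$ has a natural map $u:W\to Q$ which is affine on simplices. Call $W$ *good* if $u(W)\subset B(L,15s_0)$ and $fu$ is null-homotopic on the $m$-skeleton of $W$. Let $W^*$ be the disjoint union of the finitely many good complexes, and let $Y$ be its quotient by its $m$-skeleton.

Up to homotopy, $fu:W^*\to L$ factors through a pointed cellular map $Y\to L$. Let $C_0$ be the reduced mapping cone of this map. It is obtained from $L$ by attaching finitely many cells of dimension at least $m+2$, and $fu:W^*\to C_0$ is null-homotopic.

The quotient map $C_0\to C_0/L=\Sigma Y$ is a rational homology equivalence of simply connected spaces, so it is an isomorphism on rational homotopy groups. The rational Hurewicz map of a simply connected suspension is onto [8, Theorem 24.5]. Hence $\tilde H_*(C_0;\mathbb Q)$ has a basis represented by maps of spheres, of dimensions at least $m+2$. Attach cells along these maps to get $C$. It has finite reduced homology, so it is a target.

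Suppose now that $P$ is represented in $Z(K,s)$; in particular $P\subset B(L,2s_0)$. Take $S$ from Lemma 3(a), and let $W$ be the complex whose simplices are the nonempty subsets of the sets $S(x)$. Then $u(W)\subset B(L,5s_0)$. On the $m$-skeleton of $W$, assign to each point the vertex set of the smallest simplex containing it. This carrier and the map $u$ satisfy the hypotheses of Lemma 5, since $m+1\le n_{m+1}$. So $W$ is good.

Weights for $S$ define a map $\lambda:P\to W$ with $d(u\lambda(x),x)\le3s_0$. Thus $f|_P\simeq fu\lambda$, which is null-homotopic in $C$. ∎

It remains to produce adapted sets which are essential. We use the following two results.

*Miller's theorem* [19, Theorem A]. If $G$ is a locally finite group and $C$ is a connected finite-dimensional CW complex, then the space of pointed maps from $K(G,1)$ to $C$ is weakly contractible.

*Zabrodsky's lemma* [6, Proposition 3.4]. Let $E\to E_1$ be a fibration over a connected base with fibre $E_0$, all three spaces having CW type. If the inclusion of constants $C\to\operatorname{Map}(E_0,C)$ is a weak equivalence, then so is $\operatorname{Map}(E_1,C)\to\operatorname{Map}(E,C)$.

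**Lemma 7.** *Let $C$ be a target. Let $E$ be a simply connected CW complex with only finitely many nonzero homotopy groups, all finitely generated. Then the inclusion of constants $C\to\operatorname{Map}(E,C)$ is a weak equivalence.*

*Proof.* Call a connected space negligible if it satisfies the conclusion, or equivalently if its space of pointed maps to $C$ is weakly contractible. By Zabrodsky's lemma, if the fibre of a fibration is negligible, then the base is negligible exactly when the total space is. The path fibration shows that $K(G,i+1)$ is negligible whenever $K(G,i)$ is.

By Miller's theorem $K(G,1)$ is negligible for finite $G$ and for $G=\mathbb Q/\mathbb Z$. The space $K(\mathbb Q,2)$ is negligible by obstruction theory, since its reduced cohomology with finite coefficients vanishes. The fibration $K(\mathbb Q/\mathbb Z,1)\to K(\mathbb Z,2)\to K(\mathbb Q,2)$ then shows that $K(\mathbb Z,2)$ is negligible. Taking products, $K(G,i)$ is negligible for all finitely generated abelian $G$ and all $i\ge2$. Now use the Postnikov tower of $E$. ∎

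We note a simple reduction. Suppose an open set $V\subset B(L,s_0)$ of $Q$ contains a compact set which is $C$-essential for certain targets $C$. Then $V$ contains a polyhedron with the same property, involving only finitely many coordinates. Indeed, a sufficiently long coordinate projection of the compact set is homotopic within $V$ to its inclusion, and the image lies in a finite union of finite-dimensional boxes in $V$.

**Lemma 8.** *Let $\mathcal C$ be a finite set of targets. Let $V\subset B(L,s_0)$ be open in $Q$ and contain a compact set which is $C$-essential for all $C\in\mathcal C$. For any $n\ge2$ and $\epsilon>0$ there is an open $(n,\epsilon)$-flat set $V'\subset V$ which also contains such a compact set.*

*Proof.* Take a polyhedron $P\subset V$ as in the reduction, triangulated with mesh at most $\epsilon/3$. We define a countable CW complex $E=\bigcup E_\sigma$, where $\sigma$ runs over the simplices of $P$, by induction on $\dim\sigma$.

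If $\dim\sigma\le2$, put $E_\sigma=\sigma$. Otherwise form $E_\sigma$ from $\bigcup_{\tau\subsetneq\sigma}E_\tau$ by attaching new cells of dimension at least $n+2$ which kill all homotopy groups in dimensions greater than $n$. Then $E_\sigma\cap E_\tau=E_{\sigma\cap\tau}$, and the $(n+1)$-skeleton of $E_\sigma$ is the $2$-skeleton of $\sigma$. The latter is a simply connected finite complex, so its homotopy groups are finitely generated. Hence Lemma 7 applies to each $E_\sigma$. Since simplices are contractible, the identity on the $2$-skeleton extends to a map $\omega:E\to P$ with $\omega(E_\sigma)\subset\sigma$.

Let $C\in\mathcal C$. By Lemma 7, $\operatorname{Map}(\sigma,C)\to\operatorname{Map}(E_\sigma,C)$ is a weak equivalence for each $\sigma$. The functor $\operatorname{Map}(\cdot,C)$ takes a union of two subcomplexes to a homotopy pullback over their intersection. Induction on the number of simplices therefore shows that $\operatorname{Map}(P,C)\to\operatorname{Map}(E,C)$ is a weak equivalence. So $f\omega:E\to C$ is essential.

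This map is already essential on a finite subcomplex. For otherwise, exhaust $E$ by an increasing sequence of finite subcomplexes. On each of them the homotopies from $f\omega$ to a fixed constant, taken up to homotopy relative to the ends, form a nonempty set. This set is finite because the homotopy groups of $C$ are finite. König's lemma gives a compatible sequence of classes, and homotopy extension gives a null-homotopy on $E$. Hence we may choose a finite subcomplex $E'$ on which $f\omega$ is essential in every $C\in\mathcal C$.

A finite CW complex is a Euclidean neighbourhood retract. Add to $\omega$ a small embedding of $E'$ in coordinates not used by $P$. This gives an embedding $\iota:E'\to V$ which is within $\epsilon/3$ of $\omega$ and homotopic to it in $V$. So $\iota(E')$ is $C$-essential for all $C\in\mathcal C$. Let $V'\subset V$ be an open neighbourhood of $\iota(E')$ with a retraction $\pi:V'\to\iota(E')$ which moves points by at most $\epsilon/3$.

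To check flatness, let $R\subset V'$ be a polyhedron of dimension at most $n$, and put $h=\iota^{-1}\pi:R\to E'$. Treat the cells of $E'$ of dimension at least $n+2$ in order of decreasing dimension. For each, perturb the map within the open cell so that it misses a point, and then retract radially to the boundary. A value in a subcomplex $E_\sigma$ stays in $E_\sigma$ throughout. We end with a map $h'$ of $R$ into the $2$-skeleton of $P$ such that $h'(y)$ and $\omega h(y)$ always lie in a common simplex.

Let $\Lambda(y)$ be the vertex set of the smallest simplex containing $h'(y)$. This is a carrier with $|\Lambda(y)|\le3$ and $\Lambda(y)\subset B(y,\epsilon)$. ∎

We can now prove the main theorem.

**Theorem 9.** *Let $0<p<1$. There are closed subspaces $Z_t$ of $\ell_p$, $t\in\{0,1\}^{\mathbb N}$, such that:*

*(a) no $Z_t$ is admissible;*

*(b) for every separable metric space $Y$, the set of $t$ for which $Z_t$ is homeomorphic to a retract of $Y$ is countable.*

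*In particular, $\ell_p$ has $2^{\aleph_0}$ pairwise non-homeomorphic closed infinite-dimensional subspaces.*

*Proof.* A *stage of length $m$* consists of a scale $(s_0,\dots,s_m)$, a compact set $D$ adapted to it, and a finite set $\mathcal C$ of targets with $L\in\mathcal C$. We require the interior of $D$ to contain a compact set which is $C$-essential for all $C\in\mathcal C$. The initial stage has $m=0$, $D=B(L,s_0)$ and $\mathcal C=\{L\}$.

Any stage can be *advanced* to one of length $m+1$, with the same $\mathcal C$ and a smaller $D$. Apply Lemma 8 to the interior of $D$, with $n=n_{m+2}$ and $\epsilon=s_m/2$. We get a flat open set $V'$ containing a compact set $P'$ which is $C$-essential for all $C\in\mathcal C$. Prolong the scale by a number $s_{m+1}$ so small that
$$32N_{m+1}^2s_{m+1}\le\tfrac12s_m,\qquad B(P',33N_{m+1}^2s_{m+1})\subset V'.$$
Replace $D$ by $B(P',s_{m+1})$. Then (6) holds for $k=m+1$, and it is inherited for $k\le m$.

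Next we give every stage two successors. Choose a polyhedron $P$ in the interior of $D$ which is $C$-essential for all $C\in\mathcal C$.

The *left successor* is obtained by advancing the stage, at least once, until its length $m'$ is at least $\dim P$. Let $C^*$ be the target which Lemma 6 assigns to the resulting scale. The cells of $C^*$ outside $L$ have dimension at least $\dim P+2$. Since $P$ is $L$-essential, cellular approximation shows that it is $C^*$-essential.

We may therefore return to the original stage and add $C^*$ to $\mathcal C$. Advancing this new stage once gives the *right successor*.

Starting from the initial stage, each $t\in\{0,1\}^{\mathbb N}$ determines a sequence of stages, with $0$ meaning left and $1$ meaning right. Their scales combine to an infinite scale $s^t$. Their sets $D$ decrease to a nonempty compact set $K_t$, which is adapted to $s^t$. Moreover $K_t$ is $C$-essential for every target $C$ occurring in the sequence. Indeed, $C$ is an absolute neighbourhood retract, so a null-homotopy on $K_t$ would extend to a neighbourhood, and hence to all sufficiently late sets $D$. Put
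$$Z_t=Z(K_t,s^t),$$
and let $j_t:K_t\to Z_t$ be the corresponding map.

If $Z_t$ were admissible, Lemma 3(b) would give a carrier on $K_t$ to which Lemma 5 applies, with $u$ the inclusion and $m$ large. Then $K_t$ would not be $L$-essential. This proves (a).

To prove (b), suppose that for uncountably many $t$ there are maps $i_t:Z_t\to Y$ and $q_t:Y\to Z_t$ with $q_ti_t$ the identity. In $Q\times Y$ consider
$$\Gamma_t=\{(x,i_tj_t(x)):x\in K_t\},$$
$$U_t=\bigcup_{x'\in K_t}\{(x,y):d(x,x')<s_0,\ \|q_t(y)-j_t(x')\|^p<\tfrac14\}.$$
The set $\Gamma_t$ is compact and $U_t$ is an open neighbourhood of it. Take a countable base of $Q\times Y$ which is closed under finite unions. For each $t$ some member of the base lies between $\Gamma_t$ and $U_t$. Two distinct indices $t,t'$ must share such a member, so $\Gamma_t\subset U_{t'}$ and $\Gamma_{t'}\subset U_t$.

We may assume that at the stage where they separate, $t'$ goes left and $t$ goes right. Let $C^*$ be the target introduced there. Then $K_t$ is $C^*$-essential. On the other hand, the inclusion $\Gamma_t\subset U_{t'}$ says that $K_t$ is represented in $Z_{t'}$ by the map $q_{t'}i_tj_t$. Since $s^{t'}$ begins with the scale of the left successor, this contradicts Lemma 6.

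By (a) every $Z_t$ is infinite-dimensional. By (b) each homeomorphism class contains $Z_t$ for only countably many $t$, so there are $2^{\aleph_0}$ classes. ∎

## 3. Applications to retractions and sections

Following [15], we say that a quasi-Banach space has the *strong approximation property* if its identity operator is strongly approximable. The spaces $Z_t$ fail this property for a purely topological reason.

**Theorem 10.** *No $Z_t$ is homeomorphic to a retract of an admissible metric linear space. In particular:*

*(a) $Z_t$ is not an absolute retract, and is not homeomorphic to any Banach space;*

*(b) $Z_t$ is not homeomorphic to any quasi-Banach space with the strong approximation property;*

*(c) the quotient map $\ell_p\to\ell_p/Z_t$ has no continuous right inverse, and neither has any quotient map of $\ell_p$ onto $Z_t$.*

*Proof.* Let $X$ be admissible, and let $i:Z_t\to X$ and $q:X\to Z_t$ be maps with $qi$ the identity. Let $u$ be a map from a compact metric space $K$ into $Z_t$. Choose finite-dimensional maps $g_n$ converging uniformly to $iu$. By compactness $qg_n\to u$ uniformly.

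For fixed $n$, the set $g_n(K)$ has arbitrarily fine finite open covers of some fixed multiplicity $N$. Using subordinate partitions of unity, we approximate $q$ uniformly on this set by maps $\sum\lambda_l(y)q(y_l)$, since the error at each point is a sum of at most $N$ small terms (cf. [20]). Thus $u$ is a uniform limit of finite-dimensional maps. So $Z_t$ is admissible, contrary to Theorem 9.

Normed spaces are admissible, and every metric space embeds as a closed subset of a normed space. This gives (a).

For (b), consider the operators on a quasi-Banach space which can be approximated, uniformly on each compact set, by finite-rank operators. They form a linear space containing the finite-rank operators. It is closed under pointwise limits of bounded nets, since such nets converge uniformly on compact sets. Hence the strong approximation property implies admissibility.

In particular $\ell_p$ is admissible, which gives the second assertion of (c). If the quotient map $\pi:\ell_p\to\ell_p/Z_t$ had a continuous right inverse $\sigma$, we could arrange that $\sigma(0)=0$. Then $x\mapsto x-\sigma\pi(x)$ would retract $\ell_p$ onto $Z_t$. ∎

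The existence of continuous right inverses for quotient maps of quasi-Banach spaces is asked about in [1].

We show next that no degree of convexity $p<1$ restores Kadec's theorem, even if all such degrees hold at once. A *$p$-norm* is a quasi-norm satisfying $\|x+y\|^p\le\|x\|^p+\|y\|^p$.

**Theorem 11.** *There are $2^{\aleph_0}$ pairwise non-homeomorphic separable quasi-Banach spaces, none of them admissible, each of which has an equivalent $r$-norm for every $0<r<1$.*

*Proof.* Take $p=1/2$ and $p_k=(k+1)/(k+2)$. We make two changes in Section 2. Define $\eta_{k+1}$ by
$$\eta_{k+1}^{1-p_{k+1}}c_{k+1}^{p_{k+1}}=\tfrac12\eta_k.$$
Let the $k$-th block of $j(x)$ be $\big(2^{-k}|\Pi_k|^{-1/p_k}\phi(x)\big)_{\alpha\in\Pi_k,\,\phi\in\alpha}$, regarded as a vector in a finite-dimensional $\ell_{p_k}$-space, and combine the blocks in an $\ell_1$-sum.

An $\ell_1$-sum of $r$-normed spaces is $r$-normed, by Minkowski's inequality in $\ell_{1/r}$. So the ambient space is $\frac12$-normed. It has an equivalent $r$-norm for every $r<1$, because the blocks with $p_k<r$ span a finite-dimensional space.

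The $k$-th block of $j(x)$ has quasi-norm at most $4\cdot2^{-k}$. Hence $j$ is continuous and $\|j(x)\|^p\le4$. If $\|z\|^p<5$, then (2) holds with exponent $p_k$, since $25\cdot2^k\le c_k$. As $p_0=p$, the proof of Lemma 2 is otherwise unchanged. The later arguments use the quasi-norm only through Lemma 2, so Theorem 9(a),(b) hold for the new spaces. ∎

## 4. Compact spaces with the density property

Klee's question can also be asked for a fixed compact metric space $K$. Write $C(K)\otimes X$ for the finite-dimensional maps in $C(K,X)$, and give $C(K,X)$ the topology of uniform convergence. Shuchat [20] proved that $C(K)\otimes X$ is dense when $K$ has finite covering dimension. Lemma 3 leads to a necessary and sufficient condition. Its proof needs no homotopy theory.

**Theorem 12.** *Let $K$ be a nonempty compact metric space and let $0<p<1$. The following are equivalent.*

*(a) $C(K)\otimes X$ is dense in $C(K,X)$ for every topological vector space $X$.*

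*(b) $C(K)\otimes X$ is dense in $C(K,X)$ for every closed subspace $X$ of $\ell_p$.*

*(c) For every sequence $(r_n)_{n\ge1}$ of positive numbers there is a carrier $S$ from $K$ to $K$ such that $S(x)\cup\{x\}$ is $(n,r_n)$-small for all $x\in K$ and $n\ge1$.*

*Proof.* Clearly (a) implies (b).

Assume (b). We may suppose that $(r_n)$ decreases. Take $M=K$ and choose an infinite scale with $6s_0\le r_{N_1}$ and $8s_k\le r_{N_{k+1}}$ for $k\ge1$. Apply (b) to $X=Z(K,s)$, and let $S$ be the carrier given by Lemma 3(b). The set $S(x)\cup\{x\}$ has diameter at most $6s_0$, which settles the cases $n\le N_1$. It is also $(N_k+1,8s_k)$-small, which settles the cases $N_k<n\le N_{k+1}$. So (c) holds.

Assume (c). Let $u\in C(K,X)$ and $\epsilon>0$. Let $|\cdot|$ be a continuous F-seminorm on $X$; thus it is subadditive and $|\xi v|\le|v|$ for $|\xi|\le1$. Such functions determine the topology of $X$. Choose $r_n$ so that
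$$|u(x)-u(y)|\le\frac{2^{-n}\epsilon}{n+1}\qquad\text{when }d(x,y)\le r_n.$$
Take $S$ as in (c), with weights $(\lambda_a)$, and put $g(x)=\sum\lambda_a(x)u(a)$. Then $g\in C(K)\otimes X$.

Fix $x$ and let $A=S(x)\cup\{x\}$. Choose sets $A_n\subset A$ with $|A_n|\le n$ and $A\subset B(A_n,r_n)$, taking $A_1=\{x\}$ and $A_n=A$ for $n\ge|A|$. The vector $g(x)$ is the integral of $u$ against a probability measure on $A$. For $n=|A|-1,\dots,1$ in turn, move the mass at each point of $A_{n+1}$ to a point of $A_n$ within distance $r_n$. This step changes the integral by a sum of at most $n+1$ terms, whose F-seminorms total at most $2^{-n}\epsilon$. At the end the integral is $u(x)$. Hence $|g(x)-u(x)|\le\epsilon$, and (a) follows. ∎
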